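# Nussbaum's theorem in every dimension: exchanging Poisson for Gaussian noise one scale at a time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that density estimation, Poisson intensity estimation and Gaussian white noise on $[0,1]^d$ are asymptotically equivalent over Hölder or Sobolev balls of densities bounded below if and only if the smoothness satisfies $s>d/2$. In that case the Le Cam distance to white noise is of exact order $n^{-(2s-d)/(4s+2d)}$. We also find the exact threshold for all Besov balls with $1\le p,q\le\infty$. The upper bounds come from one theorem, valid on an arbitrary sample space. Its proof uses a birth-and-death dynamics that moves one frequency band of the signal from a Poisson process into a Gaussian vector. Finally, we show that even polynomial covering numbers in the supremum norm do not imply equivalence.

## 1. Introduction

Kolaczyk and Nowak [9] showed that Gaussian, Poisson and multinomial likelihoods factorize along the Haar basis. They used this to carry risk bounds for wavelet estimators over to count and categorical data. Their results stop at smoothness one, and they considered it "unrealistic to expect" a complete decoupling for smoother wavelets.

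The underlying question is whether count data can be reduced to the Gaussian sequence model, which decouples in every orthonormal basis, for all statistical purposes at once. We answer this question in every dimension and determine the order of the error.

### 1.1 The experiments

Let $(\mathcal X,\mu)$ be a standard Borel probability space, and let $\mathcal F$ be a class of nonnegative integrable functions on it. Write $\rho=\sqrt f$, and let $\|\cdot\|_p$ denote the norm of $L^p(\mu)$. We compare three experiments indexed by $f\in\mathcal F$.

- $\mathcal D_n$: $n$ independent observations with $\mu$-density $f$. Here $\mathcal F$ must consist of probability densities.
- $\mathcal P_n$: a Poisson process with intensity measure $nf\mu$.
- $\mathcal G_n$: the process $Y(g)=2\sqrt n\,\langle\rho,g\rangle+W(g)$, $g\in L^2(\mu)$, where $W$ is Gaussian white noise.

For experiments $\mathcal E=(P_f)$ and $\mathcal E'=(Q_f)$, the deficiency and the Le Cam distance are
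$$\delta(\mathcal E,\mathcal E')=\inf_K\sup_f \mathrm{TV}(P_fK,Q_f),\qquad \Delta(\mathcal E,\mathcal E')=\max\{\delta(\mathcal E,\mathcal E'),\delta(\mathcal E',\mathcal E)\},$$
where $K$ ranges over Markov kernels. For losses in $[0,1]$, every risk function attainable in $\mathcal E'$ is attainable in $\mathcal E$ up to $\delta(\mathcal E,\mathcal E')$. Asymptotic equivalence means $\Delta\to0$.

### 1.2 Previous results

Le Cam [11] obtained Gaussian approximations under metric dimension restrictions. Nussbaum [15] proved that the three experiments are asymptotically equivalent on $[0,1]$ for densities bounded below with Hölder smoothness $s>1/2$. Brown and Zhang [4] showed that this fails at $s=1/2$.

Brown, Carter, Low and Zhang [3] gave a constructive proof based on the Haar factorization. It covers classes on $[0,1]$ that are compact in the Haar versions of both $B^{1/2}_{2,2}$ and $B^{1/2}_{4,4}$. Low and Zhou [13] proved the equivalence of $\mathcal D_n$ and $\mathcal P_n$ under weak conditions, also in higher dimensions.

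The sharpest quantitative result is due to Ray and Schmidt-Hieber [16]. On $[0,1]$ they proved $\Delta^2\asymp n^{(1-2s)/(2s+1)}$ for Hölder smoothness $1/2<s\le1$, and they proved the lower bound for all $s$. They explain that their coupling becomes infeasible for smoother wavelets. They also note that equivalence is expected for $s>d/2$ in dimension $d>1$, but that this "requires different techniques".

The multivariate results [8, 10, 18] concern regression with errors that are already Gaussian. Carter's multinomial bound [5] needs fewer than $\sqrt n$ cells, whereas near the threshold $s=d/2$ almost $n$ coefficients carry information. To my knowledge, the multivariate conjecture and the sharp rate for $s>1$ have both remained open.

### 1.3 Results

Let $V_0\subset V_1\subset\cdots$ be finite-dimensional subspaces of $L^2(\mu)$, with orthogonal projections $\Pi_j$. We assume that there are constants $A,R,c>0$ and $\sigma>1/2$ such that, for all $j\ge0$,
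$$\|v\|_\infty\le A2^{j/2}\|v\|_2\quad\text{for all }v\in V_j,\tag{1}$$
$$\rho\ge c,\qquad \|\rho\|_2\le R,\qquad \|\rho-\Pi_j\rho\|_2\le R2^{-j\sigma}\quad\text{for all }f=\rho^2\in\mathcal F.\tag{2}$$
Put
$$\varepsilon_n=n^{-\sigma/(2\sigma+1)},\qquad r_n=\sqrt n\,\varepsilon_n^2=n^{-(2\sigma-1)/(4\sigma+2)}.$$

**Theorem 1.** Under (1) and (2), $\Delta(\mathcal P_n,\mathcal G_n)\le Cr_n$ for all $n\ge1$. If $\mathcal F$ consists of probability densities, then also $\Delta(\mathcal D_n,\mathcal G_n)\le Cr_n$. The constant $C$ depends only on $A,R,c,\sigma$.

No topology, partition or localized basis is needed. For example, the theorem applies when $\rho\ge c$ ranges over any of the following sets.

- An ellipsoid $\{\sum_k a_k\phi_k:\sum_k k^{2\sigma}a_k^2\le R^2\}$, for any uniformly bounded orthonormal system $(\phi_k)$.
- A ball of dominating mixed smoothness greater than $1/2$ on a torus of any dimension. Here the $V_j$ are given by hyperbolic crosses.
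- A Sobolev ball of order $s>d/2$ on a closed Riemannian $d$-manifold. Here (1) is Hörmander's bound on the spectral function of the Laplacian [7].

On the cube the result is sharp. For $s,R>0$, $0<c<1$ and $1\le p,q\le\infty$, let
$$\mathcal F^s_{p,q}=\Big\{f\text{ on }[0,1]^d:\ \int f=1,\ f\ge c,\ \|f-1\|_{B^s_{p,q}}\le R\Big\}.$$
Hölder–Zygmund balls correspond to $p=q=\infty$, and Sobolev balls to $p=q=2$.

**Theorem 2.** Let $d\ge1$ and $\mathcal F=\mathcal F^s_{p,q}$. Let $\mathcal E_n$ be either $\mathcal D_n$ or $\mathcal P_n$.

(a) $\Delta(\mathcal E_n,\mathcal G_n)\to0$ if and only if $s>d/\min(p,2)$.

(b) If $p\ge2$ and $s>d/2$, then as $n\to\infty$,
$$\delta(\mathcal E_n,\mathcal G_n)\asymp\delta(\mathcal G_n,\mathcal E_n)\asymp n^{-(2s-d)/(4s+2d)}.$$

The threshold $d/2$ is also the Donsker threshold for Hölder balls. One might therefore expect that an entropy condition could replace the linear approximation condition (2). It cannot.

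**Theorem 3.** Let $0<\alpha<1/2$ and $\mathcal F=\{1+\frac12k^{-\alpha}\cos(2\pi kx):k\ge1\}$ on $[0,1]$. This class is covered by $O(t^{-1/\alpha})$ supremum-norm balls of radius $t$. Nevertheless, $\delta(\mathcal G_n,\mathcal D_n)\to1$.

Finally we return to the models of [9], now in any dimension. Divide $[0,1]^d$ into $N=2^{Ld}$ equal cubes $I_i$, and put $\theta_i=N\int_{I_i}f$.

**Corollary 4.** Suppose $f\ge c$ and $\|f\|_{B^s_{2,\infty}}\le R$, where $s>d/2$. Uniformly in $N$, the following experiments are within Le Cam distance $Cn^{-(2s-d)/(4s+2d)}$ of each other:

- independent $X_i\sim\mathrm{Poisson}(n\theta_i/N)$;
- $X\sim\mathrm{Multinomial}(n;\theta/N)$, when $f$ is restricted to densities;
- independent $Y_i\sim\mathcal N(2\sqrt{n\theta_i/N},1)$.

Thus, after a randomization and up to this error, the Poisson and multinomial likelihoods factorize in every orthonormal wavelet basis. Each factor involves a single wavelet coefficient of $\sqrt\theta$.

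We do not treat densities tending to zero, for which equivalence can fail [16, 17], or the compact classes at smoothness exactly $1/2$ in [3]. For $p<2$ we determine the threshold but not the exact rate.

### 1.4 Standard facts and notation

We use the following facts [12, 19].

- **(F1)** For dominated experiments on standard Borel spaces, $\delta$ is the supremum of the deficiencies over finite subsets of the parameter set.
- **(F2)** For Poisson processes, $\mathrm{TV}(\mathrm{Poi}(a\nu),\mathrm{Poi}(b\nu))\le\|\sqrt a-\sqrt b\|_{L^2(\nu)}$. The total variation distance between two shifts of white noise is at most the $L^2$ distance between the shifts.
- **(F3)** $\mathcal P_{a+b}$ is equivalent to $\mathcal P_a\otimes\mathcal P_b$, and likewise for $\mathcal G$.

Put $\Pi_{-1}=0$, let $W_j$ be the range of $\Pi_j-\Pi_{j-1}$, and write $w_j=(\Pi_j-\Pi_{j-1})w$. Let $\phi^j$ be the vector of functions in an orthonormal basis of $W_j$. By (1), after discarding a null set,
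$$|\phi^j(x)|^2\le A^22^j.\tag{3}$$

Let $\mathcal R=\{\sqrt f:f\in\mathcal F\}$. By (2), each $\rho\in\mathcal R$ satisfies $\rho=\sum_j\rho_j$ and $\|\rho_j\|_2\le C2^{-j\sigma}$. Since $\sigma>1/2$, (1) then gives $\|\rho\|_\infty\le C$.

In Sections 3–5, constants depend only on $A,R,c,\sigma$ unless indicated. Since $\Delta\le1$, we may assume there that $n$ exceeds such a constant.

## 2. The exchange lemma

A rotation through a right angle swaps two independent Gaussian vectors, up to a sign. We construct an approximate rotation in which one of the two is replaced by a Poisson process.

Let $\nu$ be a finite measure on $\mathcal X$. Let $e=(e_1,\dots,e_k)$ be bounded functions that are orthonormal in $L^2(\nu)$. Write
$$Q(h,\theta)=\mathrm{Poi}((1+h)\nu)\otimes\mathcal N(\theta,I_k).$$

**Lemma 5.** For every $\xi>0$ there is a Markov kernel $K$, depending only on $\nu,e,\xi$, with the following property. Let $\theta\in\mathbb R^k$ and $v=\theta\cdot e$. Let $g$ satisfy $\int ge\,d\nu=0$ and $|g|+|v|\le1/2$. Put
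$$B^2=\int(|e|^2+v^2)(|g|+|v|)^2\,d\nu.$$
Then
$$\mathrm{TV}\big(Q(g+v,0)K,\ Q(g,\theta)\big)\le2B+\xi,\qquad \mathrm{TV}\big(Q(g,-\theta)K,\ Q(g+v,0)\big)\le2B+\xi.$$

*Proof.* For $0<\tau\le1$, define a kernel $K_\tau$ on pairs $(\eta,y)$, where $\eta$ is a finite point configuration and $y\in\mathbb R^k$. Put $u(x)=y\cdot e(x)$, with positive and negative parts $u^+,u^-\ge0$. The kernel performs three operations.

1. Delete each point $x$ of $\eta$ independently with probability $1-\exp(-\tau u^+(x))$.
2. Add an independent Poisson process with intensity $\tau u^-\nu$.
3. With $\eta$ now the new configuration, replace $y$ by $y+\tau G$, where $G=\int e\,d(\eta-\nu)$.

In this proof, $C$ may depend on $\nu$ and $e$, but on nothing else.

*One step.* Let $Q=Q(h,\vartheta)$, with $|h|\le1/2$ and $|\vartheta|^2\le\nu(\mathcal X)$. Expectations are taken under $Q$. Put
$$Z=y-\vartheta,\qquad I(a)=\int a\,d\eta-\int a(1+h)\,d\nu.$$
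For an integrand $a$ depending only on $x$ and $y$, the variable $I(a)$ has, given $y$, mean zero and variance $\int a^2(1+h)\,d\nu$.

After operations 1 and 2, the configuration is, given $y$, Poisson with intensity $\omega(\cdot,y)(1+h)\nu$, where
$$\omega(\cdot,y)=\exp(-\tau u^+)+\frac{\tau u^-}{1+h}.$$
For fixed $\eta$, operation 3 is a translation of $y$. So the density $D$ of $QK_\tau$ with respect to $Q$ satisfies
$$\log D=\tau Z\cdot G-\frac{\tau^2}{2}|G|^2+\int\log\omega(\cdot,y-\tau G)\,d\eta-\int\big(\omega(\cdot,y-\tau G)-1\big)(1+h)\,d\nu.$$

Both $\log\omega(\cdot,y)$ and $\omega(\cdot,y)-1$ equal $\tau\big(u^-/(1+h)-u^+\big)+O(\tau^2|y|^2)$. The coefficient of $\tau$ here is Lipschitz in $y$, and $|G|\le C(1+\eta(\mathcal X))$. Therefore $|\log D-\tau S|\le\tau^2M$, where
$$S=Z\cdot G+I\Big(\frac{u^-}{1+h}-u^+\Big),\qquad M=C\big(1+|y|+\eta(\mathcal X)\big)^3.$$

We have $ES=0$ and $EM\le C$. The variable $D-1-\tau S$ has mean zero. It is at least $-\tau^2M$, because $D\ge1+\log D$. The $L^1$ norm of a centered variable is twice the mean of its negative part, so
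$$E|D-1-\tau S|\le C\tau^2.\tag{4}$$

*The rotation.* Put
$$h_t=g+v\cos t,\qquad \vartheta_t=\theta\sin t,\qquad Q_t=Q(h_t,\vartheta_t).$$
Then $|h_t|\le1/2$ and $|\vartheta_t|^2\le\int v^2d\nu\le\nu(\mathcal X)$. Moreover,
$$\dot h_t=-\vartheta_t\cdot e,\qquad \dot\vartheta_t=\int eh_t\,d\nu.$$

Fix $t$, take $Q=Q_t$, and drop the subscript. The density $D'$ of $Q_{t+\tau}$ with respect to $Q_t$ satisfies $|\log D'-\tau S'|\le\tau^2M$, where
$$S'=Z\cdot\dot\vartheta+I\Big(\frac{\dot h}{1+h}\Big).$$
So (4) also holds for $D'$ and $S'$.

Now $G=I(e)+\dot\vartheta$ and $Z\cdot e-u^+=-(u^-+\vartheta\cdot e)$. These identities give the key cancellation:
$$S-S'=I\Big(Z\cdot e-u^++\frac{u^-+\vartheta\cdot e}{1+h}\Big)=-I\Big((u^-+\vartheta\cdot e)\frac h{1+h}\Big).$$
The variable $u^-+\vartheta\cdot e=\max(\vartheta\cdot e,-Z\cdot e)$ has second moment at most $v^2+|e|^2$. Hence
$$E(S-S')^2\le\int(v^2+|e|^2)\frac{h^2}{1+h}\,d\nu\le2B^2.$$
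Together with (4), this gives
$$\mathrm{TV}(Q_tK_\tau,Q_{t+\tau})\le\tau B/\sqrt2+C\tau^2.$$

Take $\tau=\pi/(2m)$ and $K=K_\tau^m$. Markov kernels contract total variation, so
$$\mathrm{TV}(Q_tK,Q_{t+\pi/2})\le\frac{\pi B}{2\sqrt2}+\frac Cm.$$
Choose $m$ with $C/m\le\xi$. The cases $t=0$ and $t=-\pi/2$ are the two claims. ∎

The one-sided rates $u^\pm$ resemble those of the zig-zag process [2]. Comparing a dynamics with a moving product measure is in the spirit of Yau's relative entropy method [21].

## 3. Exchanging one scale at a time

We apply Lemma 5 to $W_0,W_1,\dots$ in turn. The order matters. By the time a high-dimensional band is exchanged, only a small part of the signal remains in the Poisson process.

Define
$$\Psi_n(w)=\sum_j2^{j/2}\|w_j\|_2+\sqrt n\Big(\sum_j\|w_j\|_4\Big)^2.$$

**Proposition 6.** For each $b\in\mathcal R$ and $\xi>0$, there are kernels from $\mathcal P_n$ to $\mathcal G_n$ and from $\mathcal G_n$ to $\mathcal P_n$ whose total variation errors, at every $\rho\in\mathcal R$, are at most $C\Psi_n(\rho-b)+\xi$.

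*Proof.* Put $w=2(\rho-b)$, $h=w/b$ and $\nu=nb^2\mu$. The kernels constructed below do not depend on $\rho$.

If $\Psi_n(w)>c/(2A)$, the asserted bound is trivial for a suitable $C$. Otherwise (1) gives $\sum_j|w_j|/b\le1/2$, which we assume from now on.

The true intensity is $(1+h/2)^2\nu$. Since $|1+h/2-\sqrt{1+h}|\le h^2$, (F2) shows that replacing it by $(1+h)\nu$ costs at most
$$\sqrt n\,\|w\|_4^2/c\le\Psi_n(w)/c.$$

For each $j$ put
$$e^j=\frac{\phi^j}{\sqrt n\,b},\qquad \theta^j=\sqrt n\int w\phi^j\,d\mu,\qquad g^j=\frac1b\sum_{i>j}w_i.$$
The components of $e^j$ are orthonormal in $L^2(\nu)$ and orthogonal to $g^j$. Also $\theta^j\cdot e^j=w_j/b$. So Lemma 5 applies to $(e^j,\theta^j,g^j)$.

Let $B_j$ be the corresponding value of $B$, and put $S_j=\sum_{i\ge j}|w_i|$. By (3),
$$B_j\le\Big(\int\frac{(A^22^j+nw_j^2)S_j^2}{b^2}\,d\mu\Big)^{1/2}\le\frac1c\Big(A2^{j/2}\|S_j\|_2+\sqrt n\,\|w_j\|_4\|S_j\|_4\Big).$$
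The triangle inequality and $\sum_{j\le i}2^{j/2}\le C2^{i/2}$ give
$$\sum_jB_j\le C\Psi_n(w).\tag{5}$$

Fix $J$, and note that $\sqrt n\,\|w-\Pi_Jw\|_2\le t_J:=4R\sqrt n\,2^{-J\sigma}$.

*From Poisson to Gaussian.* For $j=0,\dots,J$, adjoin a fresh standard Gaussian vector and apply the kernel of Lemma 5 for $e^j$. Up to the sum of the errors in that lemma, the resulting law is
$$\mathrm{Poi}((1+g^J)\nu)\otimes\bigotimes_{j\le J}\mathcal N(\theta^j,I).$$
Discard the point process. Use the Gaussian vectors as coordinates in $V_J$, generate pure white noise on $V_J^\perp$, and add the known drift $2\sqrt n\,b$. The resulting drift is within $t_J$ of $2\sqrt n\,\rho$.

*From Gaussian to Poisson.* The vectors $2\sqrt n\,\langle b,\phi^j\rangle-Y(\phi^j)$ are independent, with laws $\mathcal N(-\theta^j,I)$. Generate an independent process with law $\mathrm{Poi}(\nu)$. By (F2), this law is within $t_J$ of $\mathrm{Poi}((1+g^J)\nu)$. Apply the second assertion of Lemma 5 for $j=J,\dots,0$, and discard the Gaussian vectors. Up to the accumulated errors, this produces $\mathrm{Poi}((1+h)\nu)$.

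In both directions, choose $J$ with $t_J\le\xi/2$, and use Lemma 5 with slack $\xi/(2J+2)$. The result follows from (5). ∎

## 4. A pilot estimator

To use Proposition 6 we must estimate $\rho$ in the loss $\Psi_n$ without losing a logarithm. We fit in a multiresolution norm and then interpolate, an idea going back to Nemirovski [14]. Poisson data are linear in $\rho^2$ rather than in $\rho$. We handle this with finitely many steps of Newton's iteration for the square root.

**Proposition 7.** Suppose $\mathcal F$ is finite. In each of $\mathcal P_n$ and $\mathcal G_n$ there is an estimator $\hat\rho$ with values in $\mathcal R$ such that, for every $\rho\in\mathcal R$,
$$E\Psi_n(\hat\rho-\rho)\le Cr_n,\qquad E\|\hat\rho-\rho\|_2\le C\varepsilon_n.$$
The constant does not depend on the cardinality of $\mathcal F$.

*Proof.* Write $X\prec a_n$ if $(E|X|^q)^{1/q}\le C_qa_n$ for every $q\ge1$.

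Put $\lambda=2\sigma/(2\sigma+1)>1/2$. Fix $p>4$ so large that $\alpha:=p/(2p-4)<\lambda$. Then
$$\frac14=\frac{1-\alpha}2+\frac\alpha p,\qquad \gamma:=(1-\alpha)\sigma-\frac\alpha2>0.$$
Let $J=\lfloor\log_2n\rfloor$, $j_*=(\log_2n)/(2\sigma+1)$ and $\ell_j=1+|j-j_*|$. Define the seminorm
$$\|w\|_*=\max_{j\le J}\frac{\|w_j\|_p}{\ell_j2^{j/2}}.$$
By (1), $\|w\|_*\le A\|w\|_2$.

*Step 1: deterministic bounds.* Let $w$ be a difference of two members of $\mathcal R$, so that $\|w_j\|_2\le C2^{-j\sigma}$. If $\|w_j\|_p\le t2^{j/2}$, Hölder's inequality gives
$$\|w_j\|_4\le C\min\big(t2^{j/2},\ t^\alpha2^{-j\gamma}\big).\tag{6}$$
The two expressions in the minimum both equal $t^\lambda$ when $2^j=t^{-2/(2\sigma+1)}$. So the right side of (6), summed over $j$, is at most $Ct^\lambda$.

For $j>J$, (1) gives $\|w_j\|_p\le Cn^{-1/2}2^{j/2}$. For $j\le J$ we have $\ell_j\le C\log n$. Hence
$$\|w\|_4^2\le C\big((\|w\|_*+n^{-1/2})\log n\big)^{2\lambda}.\tag{7}$$

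Next put $T=1+\sqrt n\,\|w\|_*$. Then $\|w_j\|_p\le CT\ell_jn^{-1/2}2^{j/2}$ for every $j$, and (6) gives
$$\sum_j\|w_j\|_4\le CT\varepsilon_n\sum_j\ell_j\min\big(2^{(j-j_*)/2},2^{-\gamma(j-j_*)}\big)\le CT\varepsilon_n.$$
Also,
$$\sum_j2^{j/2}\|w_j\|_2\le CTn^{-1/2}\sum_{j\le j_*}\ell_j2^j+C\sum_{j>j_*}2^{j(1/2-\sigma)}\le CTr_n.$$
Thus $\Psi_n(w)\le CT^2r_n$ and $\|w\|_2\le CT\varepsilon_n$. It therefore suffices to find $\hat\rho\in\mathcal R$ with
$$\|\hat\rho-\rho\|_*\prec n^{-1/2}.\tag{8}$$

*Step 2: noise.* Suppose a random $\zeta\in V_J$ satisfies
$$E|\zeta_j(x)|^q\le C_q(2^j/n)^{q/2}\quad\text{for all }x,\text{ all }j\le J\text{ and all even }q.\tag{9}$$
For even $q\ge p$ we then have
$$E\|\zeta\|_*^q\le\sum_{j\le J}\ell_j^{-q}2^{-jq/2}E\|\zeta_j\|_q^q\le C_qn^{-q/2}.$$
So $\|\zeta\|_*\prec n^{-1/2}$.

Given a statistic $U\in V_J$, define its *fit* to be a minimizer $\hat\rho$ of $\|U-\rho'\|_*$ over $\rho'\in\mathcal R$. The fit satisfies $\|\hat\rho-\rho\|_*\le2\|U-\rho\|_*$.

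In $\mathcal G_n$, projecting $Y/(2\sqrt n)$ onto $V_J$ gives $U=\Pi_J\rho+\zeta$, and (9) follows from (3). The fit of $U$ satisfies (8). This settles the Gaussian case.

*Step 3: Poisson statistics.* Split $\mathcal P_n$ into $L$ independent copies of $\mathcal P_{n/L}$, where $L$ will depend only on $\sigma$. For one copy $\eta$ and a function $a$ with $|a|\le C$, put
$$U_a(x)=\frac Ln\sum_{j\le J}\int\phi^j(x)\cdot\phi^j(z)\,a(z)\,\eta(dz).$$
Then $U_a=\Pi_J(a\rho^2)+\zeta$, where each $\zeta_j(x)$ is a compensated Poisson integral.

By (3), the integrand of this integral is bounded by $C2^j/n$, and its variance is at most $C2^j/n$. Its cumulant of order $i\ge2$ is therefore bounded in absolute value by
$$(C2^j/n)^{i-1}\le C^i(2^j/n)^{i/2},$$
since $2^j\le n$. This proves (9).

*Step 4: a starting value.* Using the first copy, let $b\in\mathcal R$ minimize $\|U_1-b^2\|_*$. Then $\|b^2-\rho^2\|_*\prec n^{-1/2}$. For $j=\lfloor j_*\rfloor$ it follows that
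$$\|\Pi_j(b^2-\rho^2)\|_2\le\|b^2-\rho^2\|_*\sum_{i\le j}\ell_i2^{i/2}\prec\varepsilon_n.$$
Put $w=b-\rho$, and split $w$ as $\Pi_jw+(w-\Pi_jw)$. Since $2c\le b+\rho\le C$,
$$2c\|w\|_2^2\le\langle w,b^2-\rho^2\rangle\le\|w\|_2\,\|\Pi_j(b^2-\rho^2)\|_2+C2^{-j\sigma}\|w\|_2.$$
Hence $\|b-\rho\|_4^2\le C\|b-\rho\|_2\prec\varepsilon_n\le n^{-1/4}$.

*Step 5: Newton's iteration.* Suppose $b\in\mathcal R$ is computed from earlier copies and satisfies $\|b-\rho\|_4^2\prec n^{-\kappa}$, where $1/4\le\kappa\le1/2$. On a fresh copy form
$$U=\tfrac12\big(\Pi_Jb+U_{1/b}\big)=\Pi_J\Big(\rho+\frac{(\rho-b)^2}{2b}\Big)+\tfrac12\zeta.$$
By Step 3, (9) holds conditionally on $b$. So the fit of $U$ satisfies
$$\|\hat\rho-\rho\|_*\le C\|\rho-b\|_4^2+\|\zeta\|_*\prec n^{-\kappa}.$$

If $\kappa=1/2$, this is (8). Otherwise, (7) and the inequality $2\lambda>\lambda+1/2$ give
$$\|\hat\rho-\rho\|_4^2\prec n^{-\kappa(\lambda+1/2)}.$$
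We then repeat the step with $b=\hat\rho$ and with $\kappa$ replaced by $\min\{1/2,\kappa(\lambda+1/2)\}$. Since $\lambda+1/2>1$, we reach (8) after a number of steps depending only on $\sigma$. ∎

## 5. Proof of Theorem 1

By (F1) we may assume that $\mathcal F$ is finite. We use sample splitting, as in [11, 15].

Compare $\mathcal P_n\otimes\mathcal P_n$ with $\mathcal P_n\otimes\mathcal G_n$. Compute $\hat\rho$ from the first factor by Proposition 7, and keep that factor. To the second factor apply the appropriate kernel of Proposition 6, with $b=\hat\rho$ and $\xi=r_n$. Conditioning on the first factor gives
$$\Delta(\mathcal P_n\otimes\mathcal P_n,\ \mathcal P_n\otimes\mathcal G_n)\le C\sup_\rho E\Psi_n(\hat\rho-\rho)+r_n\le Cr_n.$$
Computing the pilot from the Gaussian factor gives, in the same way,
$$\Delta(\mathcal P_n\otimes\mathcal G_n,\ \mathcal G_n\otimes\mathcal G_n)\le Cr_n.$$
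By (F3), $\Delta(\mathcal P_{2n},\mathcal G_{2n})\le Cr_n$. Since $n$ need not be an integer, this proves the first assertion.

For the second assertion we use a version of the Poissonization argument in [13, 16].

**Lemma 8.** Let $\mathcal F$ be a finite class of densities bounded below by $c_0>0$. Let $\hat f$ be an estimator in $\mathcal P_{n/2}$ with values in $\mathcal F$. For $n$ larger than an absolute constant,
$$\Delta(\mathcal D_n,\mathcal P_n)\le\frac1n+C(c_0)\sqrt{\log n}\ \sup_fE\|\hat f-f\|_2.$$

*Proof.* Put $k=2\sqrt{n\log n}<n/2$. Poisson tail bounds give
$$P(\mathrm{Poi}(n-k)>n)\le1/n,\qquad P(\mathrm{Poi}(n+k)<n)\le1/n.$$
By discarding observations, we get $\delta(\mathcal D_n,\mathcal P_{n-k})\le1/n$ and $\delta(\mathcal P_{n+k},\mathcal D_n)\le1/n$. Thinning reduces the Poisson index at no cost. Hence
$$\Delta(\mathcal D_n,\mathcal P_n)\le1/n+\delta(\mathcal P_{n-k},\mathcal P_{n+k}).$$

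Write $\mathcal P_{n-k}$ as $\mathcal P_{n/2}\otimes\mathcal P_{n/2-k}$. Compute $\hat f$ from the first factor, and add to the second a Poisson process with intensity $2k\hat f$. The resulting intensity differs from $(n/2+k)f$ by $2k(\hat f-f)$. By (F2), the error is at most $2k(c_0n/2)^{-1/2}E\|\hat f-f\|_2$. ∎

With $\hat f=\hat\rho^2$, Lemma 8 gives $\Delta(\mathcal D_n,\mathcal P_n)\le C\varepsilon_n\sqrt{\log n}\le Cr_n$. This completes the proof of Theorem 1. ∎

## 6. Upper bounds on the cube

Besov spaces on the cube are defined by restriction from $\mathbb R^d$, and extensions may be taken with support in a fixed ball. We use three standard results.

- For functions supported in a fixed ball, $B^s_{p,q}$ embeds in $B^{s'}_{2,\infty}$, where $s'=s-d(1/p-1/2)_+$. If $s'>d/2$, the latter space embeds in the bounded continuous functions [20].
- If $\Phi$ is smooth, $\Phi(0)=0$ and $s'>0$, then $g\mapsto\Phi\circ g$ maps bounded subsets of $B^{s'}_{2,\infty}\cap L^\infty$ to bounded subsets of $B^{s'}_{2,\infty}$ [1, Theorem 2.87].
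- Let $\mathcal S_l$ consist of the piecewise polynomials of coordinate degree at most $\lceil s'\rceil$ on the half-open dyadic cubes of side $2^{-l}$. Let $P_l$ be the orthogonal projection onto $\mathcal S_l$ in $L^2([0,1]^d)$. Then $\|g-P_lg\|_{L^2}\le C2^{-ls'}\|g\|_{B^{s'}_{2,\infty}}$ [6].

Fix a smooth $\Phi$ with $\Phi(0)=0$ and $\Phi(t)=\sqrt t$ for $t\ge c$.

**Upper bounds in Theorem 2.** If $s>d/\min(p,2)$, then $s'>d/2$, and the functions $\sqrt f=\Phi\circ f$ are bounded in $B^{s'}_{2,\infty}$. Take $V_j=\mathcal S_{\lfloor j/d\rfloor}$. Equivalence of norms on polynomials and scaling give (1). The approximation bound above gives (2) with $\sigma=s'/d$. So Theorem 1 applies. For $p\ge2$ we have $s'=s$, and $r_n=n^{-(2s-d)/(4s+2d)}$. ∎

**Proof of Corollary 4.** Let $\mu$ be uniform on the centers $x_i$ of the cubes $I_i$. The three experiments are $\mathcal P_n,\mathcal D_n,\mathcal G_n$ for the function $x_i\mapsto\theta_i$. Let $V_j$ be the restriction of $\mathcal S_l$ to the centers, where $l=\lfloor j/d\rfloor$ and $s'=s$. We check (1) and (2) uniformly in $L$.

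If $l\ge L$, then $V_j$ contains all functions on the centers. The approximation error is zero, and (1) holds with $A=1$.

Suppose $l<L$. Each dyadic cube of side $2^{-l}$ contains a regular midpoint grid. On such a grid, the maximum modulus of a polynomial of bounded degree is at most $C$ times its root mean square. This is trivial for grids of bounded size. For large grids it follows because the discrete Gram matrices converge to the nonsingular Lebesgue Gram matrix. This proves (1).

For (2), let $F$ be the convolution of an extension of $f$ with the uniform density on a centered cube of side $2^{-L}$. Convolution with a probability density does not increase the Besov norm. So $g=\Phi\circ F$ is continuous and bounded in $B^s_{2,\infty}$, and $g(x_i)=\sqrt{\theta_i}$.

By continuity of $g$, the series $g-P_lg=\sum_{k>l}(P_kg-P_{k-1}g)$ converges uniformly. A dyadic cube of side $2^{-k}$ has $\mu$-mass at most $\max(2^{-kd},2^{-Ld})$. Equivalence of norms on each cube therefore gives
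$$\|P_kg-P_{k-1}g\|_{L^2(\mu)}\le C2^{-ks}\max\big(1,2^{(k-L)d/2}\big).$$
Since $s>d/2$, the sum over $k>l$ is at most $C2^{-ls}$. This proves (2) with $\sigma=s/d$, and Theorem 1 applies. ∎

## 7. Lower bounds

Following [4, 16], we compare Bayes risks on a hypercube, using an asymmetric prior as in [16]. A Fourier formula gives the required second-order expansion.

Fix $\psi\in C_c^\infty((0,1)^d)$ with $\int\psi=0$, $\int\psi^2=1$ and $\kappa:=\int\psi^3\ne0$. Divide the cube into $D=M^d$ equal cells. Let $\psi_k$ be the translate of $\psi(M\,\cdot)$ supported in cell $k$. For a fixed $\beta>0$, put
$$m=n/D,\qquad a=\beta/\sqrt m,\qquad f_\theta=1+a\sum_k\theta_k\psi_k,\quad\theta\in\{0,1\}^D.$$

**Lemma 9.** Suppose $D\to\infty$ and $m\to\infty$. On the family $\{f_\theta\}$, both $\delta(\mathcal P_n,\mathcal G_n)$ and $\delta(\mathcal G_n,\mathcal P_n)$ are eventually at least $c'\min(1,D/\sqrt n)$, for some constant $c'>0$.

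*Proof.* Each experiment is a product of $D$ identical binary experiments. For a binary experiment with positive densities $p_0,p_1$, put
$$B(x)=\int\min(p_0,e^xp_1),\qquad H(z)=\int p_0^{1-z}p_1^z,\qquad z=\tfrac12+iu.$$
We have $\min(1,e^y)=e^{y/2}e^{-|y|/2}$. Fourier inversion for $e^{-|y|/2}$ and Fubini's theorem give
$$B(x)=\frac1{2\pi}\int_{\mathbb R}\frac{e^{zx}H(z)}{1/4+u^2}\,du.\tag{10}$$

For a single cell, $H_P=\exp(h_P)$ and $H_G=\exp(h_G)$, where
$$h_P=m\int\big((1+a\psi)^z-1-za\psi\big),\qquad h_G=2z(z-1)\,m\int\big(\sqrt{1+a\psi}-1\big)^2.$$
Taylor expansion in $a$ shows that $\sqrt m\,|h_P-h_G|\le C|z|^3$ for all $u$. For fixed $u$, it also shows that both $h_P$ and $h_G$ tend to $z(z-1)\beta^2/2$, and that
$$\sqrt m\,(h_P-h_G)\to\beta^3\kappa\,z(z-1)\Big(\frac{z-2}6+\frac14\Big)=-\frac{\beta^3\kappa}6\Big(\frac14+u^2\Big)iu.$$

To pass to the limit in (10), fix $T>0$. For $|u|\le T\sqrt m$ and large $m$,
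$$\operatorname{Re}h_P\le-m\int\sqrt{1+a\psi}\,\big(1-\cos(u\log(1+a\psi))\big)\le-c_Tu^2.$$
For the last inequality, restrict the integral to $\{0<|\psi|\le1/(2\beta T)\}$. This set has positive measure, and on it the argument of the cosine lies in $[-1,1]$. A bound of the same form holds for $\operatorname{Re}h_G$.

Dominated convergence therefore applies on $|u|\le T\sqrt m$. Since $|H|\le1$, the remaining range contributes at most $C/T$ to $\sqrt m\,(B_P-B_G)(x)$ for $x=\pm1$. Letting $m\to\infty$ and then $T\to\infty$, we obtain
$$\sqrt m\,\big(B_P(x)-B_G(x)\big)\to-\frac{\beta^3\kappa}6\,e^{x/2-\beta^2/8}\varphi_\beta'(x),\tag{11}$$
where $\varphi_\beta$ is the $\mathcal N(0,\beta^2)$ density. The limits at $x=1$ and $x=-1$ are nonzero and have opposite signs.

Now give the $\theta_k$ independent priors with odds $e^x$, where $x=\pm1$. The Bayes error probabilities for one coordinate are
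$$\pi_P=\frac{B_P(x)}{1+e^x},\qquad \pi_G=\frac{B_G(x)}{1+e^x}.$$
They have a common limit in $(0,1)$.

Use the loss $\mathbf 1\{\#\{k:\hat\theta_k\ne\theta_k\}>t\}$, with $t=\lfloor D\pi_G\rfloor$. The coordinates are independent under the posterior, so the coordinatewise Bayes rule makes the number of errors stochastically smallest. The two Bayes risks are therefore $P(\mathrm{Bin}(D,\pi)>t)$, for $\pi=\pi_P$ and $\pi=\pi_G$.

This probability is increasing in $\pi$, with derivative $D\,P(\mathrm{Bin}(D-1,\pi)=t)$. By Stirling's formula, the derivative is at least a constant times $\sqrt D$ when $|\pi-\pi_G|\le D^{-1/2}$. By (11), the Bayes risks thus differ by at least $c'\min(1,\sqrt{D/m})$. The choice of $x$ gives either sign. Since $\sqrt{D/m}=D/\sqrt n$, the lemma follows. ∎

**Lower bounds in Theorem 2.** For an integer $k>s$, we have the interpolation inequality [20]
$$\|g\|_{B^s_{p,q}}\le C\|g\|_{L^p}^{1-s/k}\|g\|_{W^{k,p}}^{s/k}.$$
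It gives $\|f_\theta-1\|_{B^s_{p,q}}\le CaM^s=C\beta n^{-1/2}M^{s+d/2}$. Choose $M$ as follows.

- If $s>d/2$, take $M=\lfloor n^{1/(2s+d)}\rfloor$. Then $D/\sqrt n\asymp n^{-(2s-d)/(4s+2d)}$.
- If $s\le d/2$, take $M=\lfloor n^{1/(2d)}\rfloor$. Then $D/\sqrt n\to1$.

In both cases $f_\theta\in\mathcal F^s_{p,q}$ for small $\beta$ and large $n$, so Lemma 9 applies. On this family, Lemma 8 with $\hat f=1$ gives
$$\Delta(\mathcal D_n,\mathcal P_n)=O\big(\sqrt{(\log n)/m}\big)=o\big(\sqrt{D/m}\big).$$
So the lower bounds also hold for $\mathcal D_n$. This proves (b), and it proves nonequivalence for $s\le d/2$.

It remains to treat $s\le d/p$. Consider the two densities $1$ and $1+\beta\psi(n^{1/d}\,\cdot)$. By the interpolation inequality, their difference has Besov norm at most $C\beta n^{s/d-1/p}\le C\beta$. So both lie in $\mathcal F^s_{p,q}$ for small $\beta$.

On this pair, $\mathcal P_n$ and $\mathcal G_n$ are equivalent, by rescaling, to two binary experiments that do not depend on $n$. The Poisson likelihood ratio has an atom, from the event that the bump contains no point. The Gaussian likelihood ratio has none. Binary experiments at distance zero have the same likelihood ratio law, so $\Delta(\mathcal P_n,\mathcal G_n)$ is a positive constant on this pair.

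Finally, Lemma 8 with $\hat f=1$ gives $\Delta(\mathcal D_n,\mathcal P_n)\to0$ on this pair. This completes the proof of (a). ∎

## 8. Proof of Theorem 3

The covering bound is immediate. For the deficiency, the idea is that a sample can be summarized in $O(n\log n)$ bits, whereas white noise spreads its information over far more coordinates.

Fix a large $\beta$, and put $K=\lfloor(\sqrt n/\beta)^{1/\alpha}\rfloor$. Since $\alpha<1/2$, we have $K/(n\log n)\to\infty$. Give $k$ the uniform prior on $\{K,\dots,2K-1\}$. For large $n$, the corresponding densities are
$$f_k=1+\beta_kn^{-1/2}\phi_k,\qquad \phi_k(x)=\sqrt2\cos(2\pi kx),\qquad \beta/4\le\beta_k\le\beta.$$

For $x\in[0,1]^n$, put $S_l(x)=n^{-1/2}\sum_i\phi_l(x_i)$. Let $\tilde x$ be $x$ rounded to the grid of mesh $1/(nK)$. For $l<2K$, rounding changes $S_l$ by $O(n^{-1/2})$. Define the list
$$A(x)=\{l:\ K\le l<2K,\ S_l(\tilde x)\ge\beta/8\}.$$
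Let the action space $\mathcal A$ consist of the empty set and of those lists $A(x)$ with at most $K/\beta$ elements. Then $\log|\mathcal A|=O(n\log n)$. The loss of an action $A$ is $\mathbf 1\{k\notin A\}$.

*The density experiment.* Under $f_k$, the statistic $S_l(X)$ has mean $\beta_k\mathbf 1\{l=k\}$ and variance at most $2$. For large $n$, Chebyshev's inequality gives
$$P(k\notin A(X))\le C/\beta^2,\qquad E|A(X)|\le1+CK/\beta^2,$$
with $C$ absolute. Output $A(X)$ if it has at most $K/\beta$ elements, and the empty set otherwise. By Markov's inequality, the risk is at most $C/\beta+o(1)$.

*The Gaussian experiment.* The drift is $2\sqrt n+\beta_k\phi_k+O(\beta^2n^{-1/2})$. By (F2), dropping the remainder changes risks by $o(1)$.

Let $E_0$ denote expectation under the constant drift $2\sqrt n$. The likelihood ratios with respect to this law are $L_k=\exp(\beta_kZ_k-\beta_k^2/2)$, where the $Z_k$ are independent standard normals under $E_0$. Thus $E_0L_k=1$ and $E_0L_k^2\le e^{\beta^2}$.

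The largest possible probability of success is
$$E_0\max_{A\in\mathcal A}\frac1K\sum_{k\in A}L_k\le\frac1\beta+E_0\max_{A\in\mathcal A}\frac1K\sum_{k\in A}(L_k-1).$$
Symmetrize with independent random signs, and apply the sub-Gaussian maximal inequality conditionally on $(L_k)$. This bounds the last expectation by
$$\frac2K\sqrt{2\log|\mathcal A|}\ E_0\Big(\sum_kL_k^2\Big)^{1/2}\le2\Big(\frac{2e^{\beta^2}\log|\mathcal A|}K\Big)^{1/2}\to0.$$

Comparing the two Bayes risks gives $\liminf_n\delta(\mathcal G_n,\mathcal D_n)\ge1-C/\beta$. Since $\beta$ is arbitrary, the theorem follows. ∎
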